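# Forward Selection with Shrinkage: Exact Asymptotics at Every SNR

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine the asymptotic behavior of forward stepwise regression and of orthogonal matching pursuit (OMP) when the sample size, the number of features and the number of steps grow in proportion. The design is Gaussian, and the true coefficients take finitely many values. At every sample size, the normalized residual correlations of OMP form a system of Brownian particles from which the outermost particle is repeatedly removed. For both algorithms the system converges to a free boundary problem, and we prove that this problem has a unique solution. The solution gives the limiting training error, prediction error, degrees of freedom and false discovery proportion along the whole path. It also quantifies overfitting. The first steps increase the prediction error if the signal to noise ratio (SNR) is below one, and decrease it if the SNR is above one. Optimal shrinkage of the steps strictly improves prediction at every SNR, adds no variables, and has an error that never increases with the model size. Without noise, the solution gives a sharp criterion for exact recovery by OMP under linear sparsity.

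## 1 Introduction

Consider the linear model $\mathbf y=\mathbf X\beta^*+\epsilon$, with $\mathbf X\in\mathbb R^{n\times p}$. Subset selection looks for a good least squares fit that uses few features:

$$\text{minimize }\ \|\mathbf y-\mathbf X\beta\|^2\quad\text{s.t.}\quad\|\beta\|_0\le k. \tag{1}$$

Mazumder, Radchenko and Dedieu [16] showed that the solution of (1) overfits when the SNR is low, and that shrinking the coefficients repairs much of the damage. Their bounds identify rates up to constants. In practice, (1) is often attacked greedily, by adding one feature at a time and refitting. In the simulations of Hastie, Tibshirani and Tibshirani [12], this procedure behaves much like best subset selection. It loses to the Lasso at low SNR and wins at high SNR.

**By how much does forward selection overfit?** When $k$, $n$ and $p$ are comparable, the competing methods differ by constant factors, so the question requires exact asymptotics. These are available for the Lasso [1]. To our knowledge, they have not been available for forward selection, even when $\mathbf y$ is pure noise. The procedure does not solve a convex problem, so Gaussian comparison methods do not apply. It also takes order $n$ discontinuous steps, which puts it outside the state evolution theory for a fixed number of iterations.

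We answer the question by changing the clock. Measure time by the reciprocal of the mean squared residual, and rescale the residual correlations by the same quantity. Each unselected feature then performs a Brownian motion, with a drift proportional to its true coefficient. A feature is selected when it reaches a moving boundary. The boundary and the drift are determined by two conservation laws.

Our results concern the greedy path, and not the global minimizer of (1). They assume independent Gaussian design entries and finitely many coefficient values. As in [16], prediction error means $\|\mathbf X\hat\beta-\mathbf X\beta^*\|^2$. We do not determine $\|\hat\beta-\beta^*\|^2$.

Section 2 defines the estimators, the particle system and the limiting problem. Section 3 states the asymptotic results and their consequences for shrinkage and exact recovery. Section 4 discusses earlier work. All proofs are in the Supplementary Material.

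## 2 Methodological Framework

### 2.1 The estimators

Let $x_1,\dots,x_p$ be the columns of $\mathbf X$, and start from $S_0=\emptyset$. Given $S_t$, let $\hat\beta_t$ be the least squares estimator supported on $S_t$, with residual $r_t=\mathbf y-\mathbf X\hat\beta_t$. Let $P_S^\perp$ be the projection onto the orthogonal complement of the columns in $S$. We obtain $S_{t+1}$ by adding the index $i\notin S_t$ that maximizes one of two criteria:

- **(OMP)** $|\langle x_i,r_t\rangle|$;
- **(FS)** $|\langle x_i,r_t\rangle|/\|P_{S_t}^\perp x_i\|$.

Rule FS is classical forward stepwise regression. It picks the feature that most reduces the residual sum of squares.

Given a piecewise continuous weight function $\omega$ on $[0,1]$, we also consider the shrunken estimator

$$\hat\beta_k^\omega=\sum_{t=1}^k\omega(t/n)\,(\hat\beta_t-\hat\beta_{t-1}). \tag{2}$$

Its support lies in $S_k$, so $k$ controls sparsity and $\omega$ controls shrinkage. This follows the separation of the two roles proposed in [16]. The choice $\omega\equiv1$ gives $\hat\beta_k$.

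### 2.2 An exact particle representation

Throughout, the entries of $\mathbf X$ are independent $N(0,1/n)$ variables, and $\epsilon\sim N(0,\sigma^2\mathbf I)$ is independent of $\mathbf X$. Define the clock and the particle positions by

$$\Theta_t=\frac{n}{\|r_t\|^2},\qquad z_i(t)=\frac{n\langle x_i,r_t\rangle}{\|r_t\|^2}.$$

We treat the noise as a feature that is never selected. Write $\epsilon=c_0x_0$, where $c_0=\sigma\sqrt n$ and $x_0\sim N(0,\mathbf I/n)$, and put $c_i=\beta_i^*$ for $i\ge1$. Let

$$U_t=\{0,\dots,p\}\setminus S_t,\qquad V_t=\frac1n\sum_{i\in U_t}c_i^2.$$

**Theorem 1.** *Fix $\beta^*$ and $\sigma\ge0$. Let $B_0,\dots,B_p$ be standard Brownian motions, and let $\chi_n^2,\chi^2_{n-1},\dots$ be chi-square variables, all independent. While $t<\min\{n-1,p\}$ and $V_t>0$, the OMP process $(S_t,\Theta_t,(z_i(t))_{i\in U_t})$ has the law of the following system. Start from $\Theta_0=n/(V_0\chi^2_n)$, and set*

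$$z_i(t)=c_iM_t+B_i(\Theta_t),\qquad M_t=\frac1{V_t}\Big[1-\frac1n\sum_{i\in U_t}c_iB_i(\Theta_t)\Big]. \tag{3}$$

*Select the index $j\in U_t\setminus\{0\}$ with the largest $|z_j(t)|$, and advance the clock to*

$$\Theta_{t+1}=\Theta_t+\frac{V_t}{V_{t+1}}\cdot\frac{z_j(t)^2}{\chi^2_{n-t-1}}. \tag{4}$$

No approximation is involved, and the design matrix has disappeared. Rule FS also uses the norms of the unselected columns, which destroys the exact representation. We will show that it has the same limit nevertheless.

### 2.3 The limiting free boundary problem

From now on, $p/n\to\alpha\in(0,\infty)$. The coefficients $\beta_i^*$ are independent copies of a variable $\beta$ with finite support $\mathcal A$, independent of $(\mathbf X,\epsilon)$. We assume $\sigma^2+\mathbb E\beta^2>0$ and write

$$\theta_0=\frac1{\sigma^2+\alpha\mathbb E\beta^2},\qquad \mathrm{SNR}=\frac{\alpha\mathbb E\beta^2}{\sigma^2}.$$

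Let $B$ be a standard Brownian motion independent of $\beta$. Given a drift $\mu$ and a boundary $b$, define

$$Z_\theta=\beta\mu(\theta)+B_\theta,\qquad T=\inf\{\theta\ge\theta_0:|Z_\theta|\ge b(\theta)\},\qquad\kappa(\theta)=\alpha\mathbb P(T\le\theta).$$

Thus $\kappa(\theta)$ is the model size at time $\theta$, divided by $n$.

**Definition 1.** A *solution* on $[\theta_0,\bar\theta]$ consists of a continuous function $\mu$ and a lower semicontinuous function $b$ with values in $(0,\infty]$. We require $b(\theta_0)=\infty$, $\kappa(\bar\theta)<\alpha\wedge1$, and, for all $\theta\in[\theta_0,\bar\theta]$,

$$\int_{\theta_0}^\theta\frac{b(s)^2}{1-\kappa(s)}\,d\kappa(s)=\theta-\theta_0, \tag{5}$$

$$\sigma^2\mu(\theta)+\alpha\mathbb E[\beta Z_\theta;\,T>\theta]=1. \tag{6}$$

Equation (5) is the limit of (4). Equation (6) is the limit of the identity $\langle\mathbf y,r_t\rangle=\|r_t\|^2$.

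## 3 Statistical Theory

### 3.1 Notation and preliminary results

Let $A=\max_{a\in\mathcal A}|a|$. A dot denotes differentiation in $\theta$. Limits of random variables are in probability as $n\to\infty$. We first show that the limiting problem is well posed.

**Theorem 2.** *There is at most one solution on any interval $[\theta_0,\bar\theta]$. Solutions exist and combine into a maximal solution on an interval $[\theta_0,\theta_*)$, with $\theta_*>\theta_0$. The functions $\mu$ and $\kappa$ are locally Lipschitz, $\kappa$ is strictly increasing, and $b$ is finite on $(\theta_0,\theta_*)$.*

*Let $\kappa_*=\lim_{\theta\uparrow\theta_*}\kappa(\theta)$. If $\sigma>0$, then $\kappa_*=\alpha\wedge1$. If $\sigma=0$, then $\kappa_*=\alpha\wedge1$ or $\theta_*=\infty$.*

In particular, when $\sigma>0$ every model size $k/n\in[0,\alpha\wedge1)$ corresponds to exactly one time $\theta$.

### 3.2 Results for forward selection

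The following is our main result.

**Theorem 3.** *Consider OMP with $\sigma\ge0$, or FS with $\sigma>0$. Fix $\theta\in[\theta_0,\theta_*)$, and let $k/n\to\kappa(\theta)$. Then*

$$\frac{\|r_k\|^2}n\to\frac1\theta,\qquad\frac{\langle\epsilon,r_k\rangle}n\to\frac{\sigma^2\mu(\theta)}\theta,$$

*and, for every $a\in\mathcal A$,*

$$\frac1n\#\{i\in S_k:\beta_i^*=a\}\to\alpha\mathbb P(\beta=a,\,T\le\theta).$$

Since $\mathbf X\hat\beta_k-\mathbf X\beta^*=\epsilon-r_k$, the usual measures of performance follow directly.

**Corollary 1.** *In the setting of Theorem 3,*

$$\frac1n\|\mathbf X\hat\beta_k-\mathbf X\beta^*\|^2\to R(\theta):=\sigma^2+\frac{1-2\sigma^2\mu(\theta)}\theta.$$

*For $\theta>\theta_0$, the false discovery proportion converges to $\mathbb P(\beta=0\mid T\le\theta)$. If $\mathbb E\beta^2>0$, the true positive proportion converges to $\mathbb P(T\le\theta\mid\beta\ne0)$. If $\sigma>0$, then*

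$$\frac{\langle\epsilon,\mathbf X\hat\beta_k\rangle}{n\sigma^2}\to1-\frac{\mu(\theta)}\theta.$$

**Remark 1.** The last limit also holds in mean, because $|\langle\epsilon,\mathbf X\hat\beta_k\rangle|\le\|\epsilon\|\|\mathbf y\|$. It therefore gives the degrees of freedom of forward selection, divided by $n$. The search degrees of freedom, in the sense of the excess over $k$ studied in [18], are $n\{1-\mu(\theta)/\theta-\kappa(\theta)\}+o(n)$.

### 3.3 Results for forward selection with shrinkage

Define, for almost every $\theta$,

$$g(\theta)=1-\sigma^2\{\mu(\theta)-\theta\dot\mu(\theta)\}.$$

The next result shows that $g(\theta)$ is the fraction of the step at time $\theta$ that should be kept.

**Theorem 4.** *Let $\sigma>0$, $\theta\in(\theta_0,\theta_*)$ and $k/n\to\kappa(\theta)$. For either selection rule,*

$$\frac1n\|\mathbf X\hat\beta_k^\omega-\mathbf X\beta^*\|^2\to R_{\rm sh}(\theta)+\int_{\theta_0}^\theta\frac{\{\omega(\kappa(s))-g(s)\}^2}{s^2}\,ds, \tag{7}$$

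*where*

$$R_{\rm sh}(\theta)=\alpha\mathbb E\beta^2-\int_{\theta_0}^\theta\frac{g(s)^2}{s^2}\,ds$$

*is the infimum of this limit over $\omega$. Moreover:*

*(A) Shrinkage always helps. At every SNR, $R_{\rm sh}(\theta)<R(\theta)$, and $R_{\rm sh}$ is nonincreasing. If $\mathrm{SNR}>0$, then $R_{\rm sh}(\theta)$ is strictly smaller than the error $\alpha\mathbb E\beta^2$ of the null model.*

*(B) Onset of overfitting. We have $\dot R=(1-2g)/\theta^2$, and $g(\theta)\to\mathrm{SNR}/(1+\mathrm{SNR})$ as $\theta\downarrow\theta_0$. Hence $R$ is strictly increasing near $\theta_0$ if $\mathrm{SNR}<1$, and strictly decreasing there if $\mathrm{SNR}>1$.*

*(C) Weak signals. For every $\bar\kappa<\alpha\wedge1$ there is $c=c(\alpha,\bar\kappa)>0$ such that, if $A\le c\sigma$, then $R$ is strictly increasing on the whole range $\kappa(\theta)\le\bar\kappa$.*

**Remark 2.** The exact price of not shrinking is $\int_{\theta_0}^\theta(1-g)^2s^{-2}ds$. Parts (A) and (C) are exact counterparts, for the greedy path, of the comparison between regularized and unregularized best subsets in [16, Section 3.4].

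**Remark 3.** The law of $\beta$ need not be known to approach $R_{\rm sh}$. Suppose that, as in the simulations of [16], a validation response $\mathbf X\beta^*+\epsilon'$ is available. Fit weights that are constant on $m$ equal blocks of steps, by least squares on this response. The fit has $m$ parameters, so it costs $O_P(m/n)$ in normalized prediction error. By (7), the limiting error tends to $R_{\rm sh}$ as $m\to\infty$.

### 3.4 Exact recovery without noise

**Theorem 5.** *Let $\sigma=0$, and let $N$ be the first step at which the OMP residual vanishes. Then $N/n\to\kappa_*$. If $\kappa_*<\alpha\wedge1$, then $\mathbb P(\hat\beta_N=\beta^*)\to1$.*

**Remark 4.** For $\alpha>1$ this is a sharp dichotomy. If $\kappa_*<1$, then OMP recovers $\beta^*$ exactly after $(\kappa_*+o(1))n$ steps. If $\kappa_*=1$, then for every $\delta>0$, with probability tending to one, none of the first $(1-\delta)n$ iterates equals $\beta^*$.

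## 4 Related work and connections to existing estimators

Most theory for greedy selection gives rates or sufficient conditions. Examples include recovery from order $k\log p$ Gaussian measurements [19], guarantees under restricted isometry [21], screening consistency [20] and approximation ratios [6].

The closest precursor is the work of Fletcher and Rangan [10]. They represent the correlations of null features through a Brownian motion, and show that about $2k\log(p-k)$ measurements suffice for a version of OMP to make no false selection. Su [17] locates the first false selection of sequential procedures. Our results cover the regime in which a positive fraction of the selections are false, and these selections alter the rest of the path. Donoho, Tsaig, Drori and Starck [8] predict phase transitions for a variant of OMP with a bounded number of stages, using a Gaussian approximation.

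The conditioning argument behind Theorem 1 is of the kind used by Bolthausen [4] and by Bayati and Montanari [1]. Joseph and Barron [14] use a closely related argument for an adaptive successive decoder. Estimator (2) is a form of averaging over nested models, as in [11], with a nesting chosen from the data. Replica calculations for the global minimizer of (1) appear in [15].

Removing extreme particles leads to free boundary problems in other settings [2, 7, 9]. If $\kappa$ is prescribed and $\beta=0$, finding $b$ is an inverse first-passage problem [5]. We take from this literature the idea of comparing tail functions through an obstacle problem. Two features of (5) and (6) prevent a direct comparison: the removal rate depends on the boundary, and particles of different types have different, self-consistent drifts. We handle them using the log-concavity of the surviving densities.

# Supplementary Material

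Positive constants $c,C$ may change from line to line. We use standard facts on weak convergence and continuous martingales from [13].

## A Proof of Theorem 1

Let $\mathcal L_t$ be the span of $\mathbf y$ and the columns in $S_t$. Suppose that index $j$ is added next, by any rule. Write the component of $x_j$ orthogonal to $\mathcal L_t$ as $\ell e$, where $\|e\|=1$ and $\ell>0$. With $u=r_t/\|r_t\|$ and $s=\langle x_j,u\rangle$, we have $P^\perp_{S_t}x_j=su+\ell e$. Therefore

$$r_{t+1}=\frac{\|r_t\|\,\ell}{s^2+\ell^2}\,(\ell u-se),$$

which gives

$$\frac{r_{t+1}}{\|r_{t+1}\|^2}=\frac{r_t}{\|r_t\|^2}-\frac{z_j(t)}{n\ell}\,e,\qquad\Theta_{t+1}=\Theta_t+\frac{z_j(t)^2}{n\ell^2}. \tag{8}$$

Now consider OMP. Let $\mathcal F_t$ contain $\mathbf y$, the columns selected so far in their order of selection, and the projections of all columns on $\mathcal L_t$. Let $\Pi_t$ be the projection in $\mathbb R^{U_t}$ onto the orthogonal complement of $(c_i)_{i\in U_t}$.

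We prove the following claim by induction. *Given $\mathcal F_t$, the coordinates of $(x_i)_{i\in U_t}$ in an $\mathcal F_t$-measurable orthonormal basis of $\mathcal L_t^\perp$ form a matrix with independent $N(0,\Pi_t/n)$ rows.*

For $t=0$, the matrix $(x_0,\dots,x_p)\Pi_0$ is independent of $\mathbf y=\sum_ic_ix_i$, and its rows are independent $N(0,\Pi_0/n)$. Rotate to a basis whose first vector is $\mathbf y/\|\mathbf y\|$. The last $n-1$ rows give the claim, and the first row gives

$$z_i(0)=c_i/V_0+\sqrt{\Theta_0}\,(\Pi_0\gamma)_i,$$

where $\gamma$ is a standard Gaussian vector. Also $\|\mathbf y\|^2=V_0\chi^2_n$.

Assume the claim at step $t$. The selected index $j$ is $\mathcal F_t$-measurable, so

$$n\ell^2=(V_{t+1}/V_t)\,\chi^2_{n-t-1},$$

where the chi-square variable is independent of the past. Condition also on $\ell e$. By Gaussian regression, the component in $\mathcal L_t^\perp$ of column $i\in U_{t+1}$ has mean $-c_ic_j\ell e/(nV_{t+1})$. The centered matrix has independent $N(0,\Pi_{t+1}/n)$ rows. Rotate to a basis whose first vector is $e$. This proves the claim at step $t+1$, and shows that

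$$\langle x_i,e\rangle=-\frac{c_ic_j\ell}{nV_{t+1}}+\frac{(\Pi_{t+1}\gamma)_i}{\sqrt n}.$$

Here $\gamma$ is a fresh standard Gaussian vector. Its component along $(c_i)$ is supplied by auxiliary randomness.

The vector $\gamma-\Pi_{t+1}\gamma$ is a multiple of $(c_i)$. Hence, by (8),

$$z_i(t+1)-z_i(t)=c_im_t\pm\sqrt{\Theta_{t+1}-\Theta_t}\;\gamma_i,$$

where neither $m_t$ nor the sign depends on $i$. The sign and the clock increment are known before $\gamma$ is drawn. The last term can therefore be realized as $B_i(\Theta_{t+1})-B_i(\Theta_t)$. This gives $z_i(t)=c_iM_t+B_i(\Theta_t)$ for some scalar $M_t$.

Finally, $\langle\mathbf y,r_t\rangle=\|r_t\|^2$ and $r_t$ is orthogonal to the selected columns. Thus $\sum_{i\in U_t}c_iz_i(t)=n$, which determines $M_t$ as in (3). ∎

## B Analysis of the free boundary problem

In this section constants may depend on the solutions under consideration. We write

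$$\tau=\theta-\theta_0,\qquad\lambda(\theta)=\sqrt{2\theta_0\log(1/\tau)},\qquad v(\theta)=\sigma^2+\alpha\mathbb E[\beta^2;T>\theta].$$

Let $w_a(\theta,\cdot)$ be the density of the measure $\alpha\mathbb P(\beta=a,\,T>\theta,\,B_\theta\in\cdot)$. Its natural domain is the relatively open set

$$\mathcal D_a=\{(\theta,y):|y+a\mu(\theta)|<b(\theta)\}.$$

### B.1 Properties of solutions

**Lemma 1.** *Every solution on $[\theta_0,\bar\theta]$ has the following properties.*

*(i) We have $b\ge c$ and $v\ge c$, and $|Z_T|=b(T)$ almost surely on $\{T\le\bar\theta\}$. The functions $\kappa$ and $\mu$ are Lipschitz, and almost everywhere*

$$\dot\kappa=\frac{1-\kappa}{b^2},\qquad|\dot\mu|\le\frac{Ab\dot\kappa}v\le\frac A{bv}. \tag{9}$$

*(ii) We have $b(\theta)\le b(s)+C(\theta-s)^{1/4}$ for $0<\theta-s\le c$. The boundary is finite on $(\theta_0,\bar\theta]$, and $b(\theta)=\lambda(\theta)+O(1)$ as $\theta\downarrow\theta_0$.*

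*(iii) Each $w_a$ is jointly continuous and log-concave in $y$. It is positive exactly on $\mathcal D_a$, where it solves $\partial_\theta w_a=\frac12\partial_{yy}w_a$. It is Lipschitz in $y$, with*

$$|\partial_yw_a(\theta,y)|\le C\Big(\sup_{s\le\theta}b(s)^{-2}+e^{-y^2/(3\theta)}\Big). \tag{10}$$

*Proof.* (i) A positive lower semicontinuous function on a compact interval is bounded away from zero. The function $v$ is nonincreasing, and $v(\bar\theta)=0$ would contradict (6). Equation (5) shows that $b$ is finite almost everywhere and that $\kappa$ is Lipschitz, with the stated derivative.

By continuity of the paths, $b(T)\le|Z_T|\le\liminf_{s\uparrow T}b(s)$. Any function is strictly smaller than its left lower limit at only countably many points. Since $T$ has no atoms, $|Z_T|=b(T)$.

By (6) and optional stopping,

$$v(\theta)\mu(\theta)=1-\alpha\mathbb E[\beta B_\theta;T>\theta]=1+\alpha\mathbb E[\beta B_T;T\le\theta]. \tag{11}$$

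Differentiating gives $v\,d\mu=\alpha\mathbb E[\beta Z_T;T\in d\theta]$, which proves (9).

(ii) By (5), every time interval $I$ satisfies

$$\alpha\mathbb E[Z_T^2;T\in I]\ge c|I|. \tag{12}$$

Suppose $b(s)<\infty$, and let $d=\theta-s$ be small. A path removed during $(s,\theta)$ at a level above $b(s)+d^{1/4}$ has moved by at least $d^{1/4}$. By the Cauchy–Schwarz inequality, such paths contribute at most $C\exp(-cd^{-1/2})$ to the left side of (12). Hence some $s_1\in(s+d/2,\theta)$ has $b(s_1)\le b(s)+d^{1/4}$.

Iterating gives times $s_m\uparrow\theta$ with $b(s_m)\le b(s)+Cd^{1/4}$. Lower semicontinuity yields the first assertion. Since $b$ is finite almost everywhere, it is finite on $(\theta_0,\bar\theta]$.

For large $C$ and small $\tau$, Gaussian tail estimates give

$$\mathbb P\big(|Z_\theta|>\lambda(\theta)-C\big)\gg\tau,\qquad\mathbb E\big[\bar Z^2;\bar Z>\lambda(\theta)+C\big]=o(\tau),$$

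where $\bar Z=\sup_{[\theta_0,\theta]}|Z|$. Since $\kappa(\theta)\le C\tau$, the first estimate gives $b(\theta)\ge\lambda(\theta)-C$. The second estimate and (12) give a time $s<\theta$ with $b(s)\le\lambda(\theta)+C$. The first assertion then bounds $b(\theta)$ from above.

(iii) Let $\varphi_s$ be the $N(0,s)$ density, and put $\nu_a(ds,dy)=\alpha\mathbb P(\beta=a,T\in ds,B_T\in dy)$. The strong Markov property gives

$$w_a(\theta,y)=\alpha\mathbb P(\beta=a)\varphi_\theta(y)-\int_{s<\theta}\varphi_{\theta-s}(y-y')\,\nu_a(ds,dy'). \tag{13}$$

The time marginal of $\nu_a$ has density at most $\dot\kappa\le b^{-2}$. Therefore $w_a$ is continuous. It satisfies $(\partial_\theta-\frac12\partial_{yy})w_a=-\nu_a$, and $\nu_a$ does not charge $\mathcal D_a$.

The paths whose graphs stay in $\mathcal D_a$ until time $\theta$ form an open convex set. Gaussian measures are log-concave, and this property is preserved by restriction to convex sets and by linear maps [3]. Hence $w_a(\theta,\cdot)$ is log-concave. Every point of $\mathcal D_a$ can be reached by a surviving path: keep $Z$ at zero, and move to the point just before time $\theta$. Since Wiener measure has full support, $w_a$ is positive on $\mathcal D_a$. By continuity it vanishes elsewhere.

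A second difference of $\varphi_s$ with step $\rho$ is at most $C\min\{s^{-1/2},\rho^2s^{-3/2}\}$, whose integral over $s>0$ is $C\rho$. Let $Q$ denote the right side of (10). For $|\rho|\le1$, formula (13) gives

$$|w_a(\theta,y)-2w_a(\theta,y+\rho)+w_a(\theta,y+2\rho)|\le Q|\rho|. \tag{14}$$

Put $m=|\partial_y\log w_a(\theta,y)|$. If $m\le1$, then $|\partial_yw_a|\le w_a\le\alpha\varphi_\theta$. If $m>1$, take $|\rho|=1/m$ in the direction in which $w_a$ decreases. Log-concavity gives $w_a(\theta,y+\rho)\le w_a(\theta,y)/e$. Then (14) yields $(1-2/e)\,m\,w_a(\theta,y)\le Q$. This proves (10). ∎

### B.2 Proof of uniqueness in Theorem 2

Let $(b,\mu)$ and $(b',\mu')$ be solutions on $[\theta_0,\bar\theta]$, built on the same $(\beta,B)$. Primes refer to the second solution. Let $\theta_1$ be the supremum of the times up to which the two agree. They agree at $\theta_1$, because $\mu$ and $w_a$ are continuous and the support of $w_a$ determines $b$.

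Suppose $\theta_1<\bar\theta$. For small $\Delta>0$, put

$$I=(\theta_1,\theta_1+\Delta],\qquad h=A\sup_I|\mu-\mu'|,\qquad\delta=h+\sup_I|b-b'|.$$

Then $\delta>0$. We treat two cases together.

- In the *regular case*, $\theta_1>\theta_0$. Lemma 1(ii) and lower semicontinuity give $\delta\to0$ as $\Delta\to0$.
- In the *initial case*, $\theta_1=\theta_0$. Lemma 1(ii) gives $\delta\le C$.

We will show that $h=o(\delta)$ and $\sup_I|b-b'|\le h+\delta/4$ as $\Delta\to0$. These two bounds contradict $\delta>0$.

**Step 1: few paths distinguish the solutions.** Let

$$D(\theta)=\alpha\mathbb E\big[1+|B_\theta|;\ \text{exactly one of }T,T'\text{ exceeds }\theta\big].$$

On this event the path survives to time $\theta_1$, and one of the two suprema $\sup_{\theta_1<s\le\theta}\{\pm Z_s-b(s)\}$ lies in $[-\delta,\delta]$.

Condition on $\beta$ and on the increments of $B$ after $\theta_1$. The event then confines $Z_{\theta_1}$ to two intervals of length $2\delta$. On these intervals $|Z_{\theta_1}|\ge\inf_{(\theta_1,\theta]}b-\delta-O$, where $O=\sup_{\theta_1\le s\le\theta}|Z_s-Z_{\theta_1}|$. Hence

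$$D(\theta)\le C\delta\,\mathbb E\Big[(1+O)\,\psi\Big(\inf_{(\theta_1,\theta]}b-\delta-O\Big)\Big],$$

where $\psi(x)=\max_a\sup_{|z|\ge x}(1+|z|)\,w_a(\theta_1,z-a\mu(\theta_1))$.

In the regular case, $\psi$ is bounded and tends to zero as $x\uparrow b(\theta_1)$. In the initial case, $\psi(x)\le Ce^{-2x^2/(5\theta_0)}$ for $x\ge0$, and the infimum of $b$ is at least $\lambda(\theta)-C$. Therefore

$$\sup_ID=o(\delta),\qquad\text{and }\ D(\theta)\le\delta\tau^{1/2}\ \text{ in the initial case.} \tag{15}$$

Clearly $|\kappa-\kappa'|\le D$. By (11), $|\mu-\mu'|\le CD$. Thus $h=o(\delta)$.

**Step 2: the densities are close.** Let $L(\theta)=C$ in the regular case, and $L(\theta)=C\lambda(\theta)^{-2}$ in the initial case. By (10), $w_a(\theta,\cdot)$ and $w_a'(\theta,\cdot)$ are $L(\theta)$-Lipschitz. This holds everywhere in the regular case, and on $\{|y|\ge\lambda(\theta)/3\}$ in the initial case.

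The difference $w_a-w_a'$ vanishes at time $\theta_1$ and at spatial infinity, and it solves the heat equation on $\mathcal D_a\cap\mathcal D_a'$. At a point $(s,y)$ outside this set, one density vanishes and the other has a zero within distance $\delta$. The difference there is at most $L(s)\delta$. Since $L$ is nondecreasing, the maximum principle gives

$$\sup_y|w_a(\theta,y)-w_a'(\theta,y)|\le L(\theta)\,\delta. \tag{16}$$

**Step 3: an inequality for the tails.** For $x>0$, define

$$F'(\theta,x)=\alpha\mathbb P(T'>\theta,|Z_\theta'|>x),\qquad G(\theta,x)=\alpha\mathbb P(T>\theta,|Z_\theta'|>x).$$

The function $G$ combines the removal time of the first solution with the drift of the second. This avoids any need to compare $\dot\mu$ with $\dot\mu'$. We have $|F'-G|\le D$, and $G(\theta,x)=0$ for $x\ge b(\theta)+h$.

Put

$$J(\theta,x)=\sum_aa\big[w_a(\theta,x-a\mu'(\theta))-w_a(\theta,-x-a\mu'(\theta))\big],$$

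and define $J'$ in the same way using $w_a'$. Write $\mathcal H=\partial_\theta-\frac12\partial_{xx}$. Integrating the equations for $w_a$ and $w_a'$ over the two tails gives, in the sense of distributions,

$$\mathcal HG\ge\dot\mu'J-\dot\kappa\quad\text{for all }x>0,\qquad\mathcal HF'=\dot\mu'J'-\dot\kappa'\quad\text{for }x<b'(\theta). \tag{17}$$

The equality holds because the second solution removes all its mass at level $b'(\theta)$.

For $\eta\in(0,1/2]$, consider

$$W(\theta,x)=F'(\theta,x)-(1-\eta)\,G(\theta,x-\delta/4).$$

Let $f'=-\partial_xF'$. Take $\delta/4<x<b'(\theta)$, and in the initial case also $x\ge\lambda(\theta)/2$. By (9) and Step 2,

$$\dot\kappa/\dot\kappa'\le1+C(D+\delta/b),\qquad|\dot\mu'|\le Cb'\dot\kappa',$$

$$|J'(\theta,x)-(1-\eta)J(\theta,x-\delta/4)|\le C(\eta f'+L\delta).$$

Substituting into (17), we find a constant $C_1$, independent of small $\Delta$, such that

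$$\mathcal HW\le\dot\kappa'\Big[-\eta+C_1\eta\,b'f'+C_1\delta\big(b'L+1/b+D/\delta\big)\Big]. \tag{18}$$

The factor $b'L+1/b+D/\delta$ is bounded in the regular case, and tends to zero with $\Delta$ in the initial case. In either case we can fix $K>0$ such that, for all small $\Delta$,

$$C_1(b'L+1/b+D/\delta)\le K/2,\qquad\eta:=K\delta\le1/2.$$

With this choice, the right side of (18) is nonpositive wherever $C_1b'f'\le1/2$.

**Step 4: locating the set where $W>0$.** Put $\Lambda=8K+4$. The function $G(\theta,\cdot)$ is a finite sum of one-sided tails of log-concave densities. The hazard rate of each tail is nondecreasing in $x$.

At time $\theta_1$, each hazard rate tends to infinity as $x\uparrow b(\theta_1)$. In the initial case this holds because the density is Gaussian. In the regular case the density decreases to zero near the endpoint, so the hazard rate there is at least $1/(b(\theta_1)-x)$.

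Fix $x_1\in(0,b(\theta_1))$ at which all these rates exceed $2\Lambda$. In the regular case, take $x_1$ so close to $b(\theta_1)$ that $C_1b'f'\le1/2$ for $x\ge x_1$, $\theta\in I$ and all small $\Delta$. This is possible because $f'\le C(b'-x)_+$.

By continuity, for small $\Delta$ the hazard rates at $x_1$ exceed $\Lambda$ throughout $\bar I$. Put $x_0=x_1+\delta/4$. For $x\ge x_0$ we obtain

$$(1-\eta)\,G(\theta,x-\delta/4)\ge e^{-2\eta+\Lambda\delta/4}\,G(\theta,x)\ge(1+\delta)\,G(\theta,x).$$

Consequently,

$$W\le D-\delta G\qquad\text{on }\bar I\times[x_0,\infty). \tag{19}$$

At time $\theta_1$ we have $D=0$, so $W\le0$. On the line $x=x_0$, the function $G$ stays bounded away from zero as $\Delta\to0$. By (15), $W\le0$ there as well.

Now take a point of $I\times(x_0,\infty)$ where $W>0$. Then $F'>0$, so $x<b'(\theta)$. In the regular case, $C_1b'f'\le1/2$ by the choice of $x_1$. In the initial case, (15) and (19) give $G(\theta,x)<\tau^{1/2}$. On the other hand,

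$$G(\theta,\lambda(\theta)/2)\ge\alpha\mathbb P\big(|Z'_\theta|>\lambda(\theta)/2\big)-\kappa(\theta)=\tau^{1/4+o(1)}.$$

Thus $x\ge\lambda(\theta)/2$. It follows that $f'\le\tau^{1/4+o(1)}$, and again $C_1b'f'\le1/2$.

**Step 5: conclusion.** By (18), $\mathcal HW\le0$ on the part of $I\times(x_0,\infty)$ where $W>0$. The function $W$ is continuous, is nonpositive on the parabolic boundary, and tends to zero as $x\to\infty$. The maximum principle gives $W\le0$.

For small $\Delta$ we have $b>x_1$ on $I$. Hence $F'(\theta,x)=0$ for $x\ge b(\theta)+h+\delta/4$, that is, $b'\le b+h+\delta/4$ on $I$. Exchanging the two solutions gives $\sup_I|b-b'|\le h+\delta/4$. Thus $\delta\le2h+\delta/4$, which contradicts $h=o(\delta)$. ∎

## C Proofs of the results in Section 3

### C.1 Two preliminary lemmas

**Lemma 2.** *Let $\bar\kappa<1$. There are constants $c,C$, depending only on $\alpha$ and $\bar\kappa$, such that with probability tending to one every set $S$ with $|S|\le\bar\kappa n$ satisfies*

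$$c\,(n\sigma^2+\|\beta^*_{S^c}\|^2)\le\|P_S^\perp\mathbf y\|^2\le C\,(n\sigma^2+\|\beta^*_{S^c}\|^2).$$

*Proof.* For fixed $S$ and $\beta^*$, the middle term has the law of $(n\sigma^2+\|\beta^*_{S^c}\|^2)\chi^2_{n-|S|}/n$. For suitable $c$ and $C$, each chi-square tail has probability at most $4^{-p}$. A union bound over the $2^p$ sets completes the proof. ∎

Fix $\bar\theta>\theta_0$ and $0<\bar\kappa<\alpha\wedge1$. Stop the algorithm at the first $t$ for which $\Theta_t>\bar\theta$ or $t=\lfloor\bar\kappa n\rfloor$. Let $\Theta^e$ be the minimum of $\bar\theta$ and the clock at that step. Put $T_i=\Theta_t$ if index $i$ is added at step $t+1$, and $T_i=\bar\theta+1$ if it is never added. By Lemma 2, with probability tending to one, $V_t\ge c$ before the stop.

**Lemma 3.** *For OMP with $\sigma\ge0$, or FS with $\sigma>0$, there are standard Brownian motions $B_i$ and scalars $M_t$ with the following properties. Error terms are uniform over steps before the stop and over unselected indices, and tend to zero in probability.*

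*(a) $z_i(t)=\beta_i^*M_t+B_i(\Theta_t)+o(1)$.*

*(b) $\langle\epsilon,r_t\rangle/\|r_t\|^2=\sigma^2M_t+o(1)$, and hence $\sigma^2M_t+n^{-1}\sum_{i\notin S_t}\beta_i^*z_i(t)=1+o(1)$.*

*(c) The selected index $j$ satisfies $|z_j(t)|\ge(1-o(1))\max_{i\notin S_t}|z_i(t)|$, and*

$$\Theta_{t+1}-\Theta_t=(1+o(1))\,z_j(t)^2/(n-t).$$

*(d) The triples $\xi_i=(\beta_i^*,B_i(\cdot\wedge T_i),T_i)$ are exchangeable. In any limit in law of $(\xi_1,\xi_2)$, the two paths are continuous martingales with quadratic variations $\theta\wedge T_1$ and $\theta\wedge T_2$, and with zero covariation. The filtration is generated by both coefficients, both paths up to time $\theta$, and $T_1\wedge\theta$ and $T_2\wedge\theta$.*

*Proof.* For OMP, all four statements follow from Theorem 1 and chi-square concentration. The martingale identities in (d) hold for each $n$, and pass to the limit by uniform integrability.

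For FS we remove one column. Define $M_t=\langle\epsilon,r_t\rangle/(\sigma^2\|r_t\|^2)$, so that (b) is exact. Let $\mathcal C$ be generated by $\beta^*$, $\mathbf y$ and $x_2,\dots,x_p$. Put

$$\tilde\epsilon=\epsilon+\beta_1^*x_1,\qquad\sigma_1^2=\sigma^2+(\beta_1^*)^2/n.$$

The vector $\tilde\epsilon$ is $\mathcal C$-measurable, and Gaussian regression gives

$$x_1=\frac{\beta_1^*\tilde\epsilon}{n\sigma_1^2}+\frac\sigma{\sigma_1}\frac\gamma{\sqrt n}, \tag{20}$$

where $\gamma$ is a standard Gaussian vector independent of $\mathcal C$.

Run FS on $\mathbf y$ without column 1, with the same stopping rule, and mark this run with tildes. It is $\mathcal C$-measurable, and it coincides with the actual run until column 1 is selected.

By (8), the vectors $d_t=\sqrt n\,\tilde r_t/\|\tilde r_t\|^2$ satisfy $\langle d_s,d_t\rangle=\tilde\Theta_{s\wedge t}$. Set $B_1(\tilde\Theta_t)=\langle\gamma,d_t\rangle$. Complete the path by independent Brownian bridges and an independent continuation. Then $B_1$ is a standard Brownian motion independent of $\mathcal C$. Taking the inner product of (20) with $nr_t/\|r_t\|^2$ and rearranging gives

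$$z_1(t)=\beta_1^*M_t+(\sigma_1/\sigma)B_1(\Theta_t)$$

until column 1 is selected. Make the same construction for every index. A union bound gives $\max_i\sup_{[0,\bar\theta]}|B_i|=O_P(\sqrt{\log n})$, which proves (a).

With overwhelming probability, the mean in (20) has norm $O(n^{-1/2})$. Apply chi-square concentration conditionally on $\mathcal C$, and take a union bound over indices and steps. This shows that $\|P_{S_t}^\perp x_i\|^2$ and $\operatorname{dist}(x_i,\mathcal L_t)^2$ both equal $1-t/n+o(1)$, uniformly over $i\notin S_t$. Together with (8), this proves (c). By (a) and (b), $M_t=O_P(1)$ uniformly, so all clock increments are $O_P(\log n/n)$.

To prove (d), fix a time $s$, and let $t$ be the last step with $\tilde\Theta_t\le s$. (If there is no such step, the claim below is immediate.) The value of $T_1\wedge s$ is determined by $\mathcal C$, the projection of $x_1$ on $\tilde{\mathcal L}_t$, and $\operatorname{dist}(x_1,\tilde{\mathcal L}_t)$.

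Take finitely many increments of $B_1$ after time $s$. By (8), up to $o_P(1)$ and independent auxiliary terms, they are functions of the projection of $\gamma$ on a $\mathcal C$-measurable subspace of $\tilde{\mathcal L}_t^\perp$ of bounded dimension. This subspace contributes $O_P(1)$ to $n(\sigma_1/\sigma)^2\operatorname{dist}(x_1,\tilde{\mathcal L}_t)^2$. The remainder is an independent noncentral chi-square variable with at least $cn$ degrees of freedom. Shifting such a variable by $O(1)$ changes its law by $o(1)$ in total variation. Thus these increments are asymptotically independent of $\mathcal C$, of $T_1\wedge s$, and of the past of $B_1$.

The run without column 1 is itself an instance of our model, with noise $\tilde\epsilon$. Let $\tilde B_2$ be the stopped path that our construction assigns to column 2 in that instance, using the same auxiliary randomness as for $B_2$. It is independent of $B_1$. Until time $T_1$ we have $\sigma_1^2\tilde M_t=\sigma^2M_t+\beta_1^*z_1(t)/n$. Hence $\tilde B_2$ agrees with $B_2(\cdot\wedge T_2)$ on $[0,T_1]$, up to $o_P(1)$.

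In any joint limit, $B_1$ is therefore a Brownian motion in a filtration that makes $T_1$ a stopping time and contains all information about particle 2 before $T_1$. This gives the martingale property and quadratic variation of $B_1(\cdot\wedge T_1)$. By symmetry, the same holds for particle 2. Up to time $T_1$, the covariation is that of the independent paths $B_1$ and $\tilde B_2$, and so it vanishes. After $T_1$ the first path is constant. ∎

### C.2 Proof of existence in Theorem 2, and proof of Theorem 3

**Step 1: limit points.** The empirical measures $m_n=p^{-1}\sum_i\delta_{\xi_i}$ are tight. So are the variables $Q_n=p^{-1}\sum_i\sup_{[0,\bar\theta+1]}|B_i|^4$. Take any subsequence along which $(m_n,\Theta^e,Q_n)$ converges in law. By Skorokhod representation, and after passing to a further subsequence, we may assume that this convergence and Lemma 3(a)–(c) hold almost surely. Denote the first two limits by $m$ and $\theta^e$, and write $(\beta,B,T)$ for the coordinates under $m$.

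Fix $s<s'$, and a bounded continuous function $\Gamma$ of $(\beta,B(\cdot\wedge s),T\wedge s)$. Let $Y$ be $\Gamma$ times the increment over $[s,s']$ of either $B_\theta$ or $B_\theta^2-\theta\wedge T$. By exchangeability and Lemma 3(d),

$$\mathbb E\Big(\int Y\,dm\Big)^2=\lim_n\mathbb E\big[Y(\xi_1)Y(\xi_2)\big]=0.$$

Apply this to a countable determining family. Almost surely, $B$ is then an $m$-martingale with quadratic variation $\theta\wedge T$. By Lévy's theorem, it extends beyond $T$ to a Brownian motion independent of $\beta$, for which $T$ is a stopping time. The law of $\beta$ is the prescribed one, by the law of large numbers.

Fix such a realization of $m$. In Steps 2 and 3, $\mathbb P$ and $\mathbb E$ refer to it.

**Step 2: the clock and the drift.** For $\theta\ge\theta_0$, the density of $B_\theta$ is at most $(2\pi\theta_0)^{-1/2}$. By weak convergence and Lemma 3(a), the number of unselected indices with $|z_i(t)|\le x$ is therefore at most $(Cx+o(1))n$. This bound is uniform in $t$, whatever the value of $M_t$.

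At least $(\alpha-\bar\kappa-o(1))n$ indices are unselected. Hence $\max_i|z_i(t)|\ge c$, and each step advances the clock by at least $c/n$. It follows that $T$ has a bounded density on $[\theta_0,\bar\theta]$. Also $\Theta_0\to\theta_0$, and $\theta^e>\theta_0$.

Lemma 3(a) and (b) give

$$V_tM_t=1-\frac1n\sum_{i\notin S_t}\beta_i^*B_i(\Theta_t)+o(1).$$

The variables $Q_n$ are bounded, and $T$ has no atoms in $[\theta_0,\bar\theta]$. Hence $V_t$ and the sum converge uniformly as functions of the clock. So $M_t$ converges uniformly to a continuous function $\mu$, which satisfies (6) on $[\theta_0,\theta^e)$. Summing the increments in Lemma 3(c) gives

$$\alpha\mathbb E\Big[\frac{Z_T^2}{1-\kappa(T)};\,T\le\theta\Big]=\theta-\theta_0,\qquad\theta<\theta^e, \tag{21}$$

where $\kappa(\theta)=\alpha\mathbb P(T\le\theta)$.

**Step 3: the boundary.** Define

$$b(\theta)=\sup\{x:\mathbb P(T>\theta,|Z_\theta|>x)>0\}.$$

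The probability is continuous in $\theta$, so $b$ is lower semicontinuous. It is positive, and $b(\theta_0)=\infty$.

Let $(Z',T')$ be an independent copy of $(Z,T)$. The event $\{T<T'\wedge\theta^e,\ |Z_T'|>|Z_T|\}$ is open. By Lemma 3(c) and the portmanteau theorem, it has probability zero. Thus $|Z_T|\ge b(T)$ on $\{T<\theta^e\}$. In particular, before $\theta^e$ the time $T$ is no smaller than the first time $T^b$ at which $|Z|\ge b$.

We claim that these two times coincide. Let $w_a\ge w_a^b$ be the surviving densities for $T$ and $T^b$. Both solve the heat equation in $\mathcal D_a$, because neither time removes mass there. They have the same initial value.

Since $T$ has a bounded density, formula (13) shows that $w_a$ is continuous. By the definition of $b$, it vanishes outside $\mathcal D_a$. The difference $w_a-w_a^b$ lies between $0$ and $w_a$, so it tends to zero on the lateral boundary and at infinity. By the maximum principle it vanishes identically. Therefore $T=T^b$ almost surely, up to time $\theta^e$.

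As in Lemma 1(i), $|Z_T|=b(T)$, so (21) becomes (5). Thus $(b,\mu)$ is a solution on every compact subinterval $[\theta_0,\theta']$ of $[\theta_0,\theta^e)$.

**Step 4: conclusion.** We have shown that solutions exist. By Section B.2, they combine into a unique maximal solution. Its regularity follows from Lemma 1.

Every limit point has $\theta^e\le\theta_*$, and either $\theta^e=\bar\theta$ or $\kappa(\theta^e-)=\bar\kappa$. If $\theta_*<\infty$ and $\kappa_*<\alpha\wedge1$, then choosing $\bar\theta>\theta_*$ and $\bar\kappa>\kappa_*$ gives a contradiction. If $\sigma>0$, then Lemma 2 bounds the clock up to step $\bar\kappa n$. Taking $\bar\theta$ large gives $\kappa_*\ge\bar\kappa$ for every $\bar\kappa<\alpha\wedge1$. This completes the proof of Theorem 2.

For Theorem 3, choose $\theta<\bar\theta<\theta_*$ and $\kappa(\bar\theta)<\bar\kappa<\alpha\wedge1$. Every limit point then has $\theta^e=\bar\theta$ and equals the unique solution. Since $\kappa$ is continuous and strictly increasing, $\Theta_k\to\theta$ and $M_k\to\mu(\theta)$ in probability. The first two assertions follow from Lemma 3(b). The third follows from the convergence of $m_n$. ∎

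### C.3 Proof of Theorem 4

The increments $\mathbf X(\hat\beta_t-\hat\beta_{t-1})=r_{t-1}-r_t$ are orthogonal, with squared norms $\|r_{t-1}\|^2-\|r_t\|^2$. Moreover,

$$\langle r_t,\mathbf X\beta^*\rangle=\|r_t\|^2-\langle\epsilon,r_t\rangle.$$

By Theorem 3, if $t/n\to\kappa(s)$, then $\|r_t\|^2/n\to1/s$ and $\langle r_t,\mathbf X\beta^*\rangle/n\to(1-\sigma^2\mu(s))/s$. The derivatives of these limits are $-1/s^2$ and $-g(s)/s^2$.

For a step function $\omega$, expanding the squared error therefore gives the limit

$$\alpha\mathbb E\beta^2+\int_{\theta_0}^\theta\frac{\omega(\kappa(s))^2-2\omega(\kappa(s))g(s)}{s^2}\,ds,$$

which equals the right side of (7). Changing $\omega$ by at most $\delta$ changes $\mathbf X\hat\beta_k^\omega$ by at most $\delta\|\mathbf y\|$ in norm. So (7) extends to piecewise continuous $\omega$. Since $g$ is bounded on $[\theta_0,\theta]$ and $\kappa$ is a homeomorphism onto its image, the integral in (7) can be made arbitrarily small.

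The formula for $\dot R$ follows by differentiation. As $\theta\downarrow\theta_0$ we have $b\to\infty$, so (9) gives $\dot\mu\to0$. Also $\mu(\theta_0)=\theta_0$, by (6). Hence

$$g(\theta)\to1-\sigma^2\theta_0=\frac{\mathrm{SNR}}{1+\mathrm{SNR}}.$$

This proves (B). The limit is less than one, and it is positive when $\mathrm{SNR}>0$. Together with (7), this proves (A).

For (C), rescale so that $\sigma=1$, which leaves $g$ unchanged, and suppose $A\le1$. In the rest of this proof, constants depend only on $\alpha$ and $\bar\kappa$. While $\kappa(\theta)\le\bar\kappa$, Lemma 2 and Theorem 3 give $\theta\le C$. Since $\theta_0\ge1/(1+\alpha)$, the density bound

$$\alpha-\bar\kappa\le2\alpha\,b(\theta)\,(2\pi\theta_0)^{-1/2}$$

gives $b\ge c$. Also $1\le v\le1+\alpha A^2$. Then (9) and (11) yield $|\dot\mu|+|\mu-1|\le CA$. Thus $|g|\le CA$, which is less than $1/2$ for small $A$. ∎

### C.4 Proof of Theorem 5

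By Theorem 3, for every $\delta>0$ we have $N\ge(\kappa_*-\delta)n$ with probability tending to one. Also $N\le n\wedge p$ almost surely. This settles the case $\kappa_*=\alpha\wedge1$.

Suppose $\kappa_*<\alpha\wedge1$, so that $\theta_*=\infty$, and fix $\bar\kappa\in(\kappa_*,\alpha\wedge1)$. By Theorem 3, for every $\delta>0$, with probability tending to one we have $\|r_k\|^2\le\delta n$ at some step $k\le\kappa_*n$.

Work on the event of Lemma 2, intersected with the event $\max_i\|x_i\|^2\le2$. Let $a_{\min}$ be the smallest nonzero value of $|\beta|$. For $t\le\bar\kappa n$,

$$\|r_t\|^2=\sum_{i\notin S_t}\beta_i^*\langle x_i,r_t\rangle\le\frac{\|\beta^*_{S_t^c}\|^2}{a_{\min}}\max_i|\langle x_i,r_t\rangle|\le\frac{\|r_t\|^2}{c\,a_{\min}}\max_i|\langle x_i,r_t\rangle|.$$

So, while $r_t\ne0$, each step reduces $\|r_t\|^2$ by at least $c^2a_{\min}^2/2$. For small $\delta$, the residual therefore vanishes within $C\delta n$ further steps, before step $\bar\kappa n$. This proves $N/n\to\kappa_*$.

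By Lemma 2, $r_N=0$ implies that $S_N$ contains the support of $\beta^*$. The selected columns are linearly independent almost surely, so $\hat\beta_N=\beta^*$. ∎
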